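\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Distinguishing curve types by nilpotent quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be a primitive closed curve on a closed surface $\Sigma$ of genus $g\geq 2$. We prove that the type of $\gamma$, that is, its mapping class group orbit, is determined by its position in the nilpotent quotients of $\pi_1(\Sigma)$, even after these are completed to complex Lie groups. The reason is a rigidity property of the Malcev completion. If an automorphism of the completion sends two non-commuting loops to loops, then the loops that it sends to loops form the fundamental group of a subsurface, and on that subgroup the automorphism is induced by a homeomorphism of $\Sigma$.

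As a consequence, for any one prime $p$, counting homomorphisms to finite $p$-groups determines $\gamma$ up to homeomorphism. Moreover, every element of $\pi_1(\Sigma)$ is profinitely rigid.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic problem about closed curves on a surface is to find invariants that tell their mapping class group orbits apart. The self-intersection number leaves finitely many possibilities. Basmajian and Mondal \cite{BM} showed that some of these are separated by the \emph{inf invariant} $m_\gamma$, the infimum of the length of $\gamma$ over all hyperbolic metrics. However, no invariant built from the hyperbolic length function can be complete, since curves of different types can have the same length in every hyperbolic metric \cite{Ho,Le,Ch}. In this paper we show that a complete invariant is provided by the nilpotent quotients of the fundamental group, and that it remains complete when all of their integral structure is discarded.

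Let $\Sigma$ be a closed oriented surface of genus $g\geq2$. Set $\Gamma=\pi_1(\Sigma)$, and let $\Gamma=\Gamma_1\supset\Gamma_2\supset\cdots$ be the lower central series. We denote by $G_n$ the complex Malcev completion of $\Gamma/\Gamma_{n+1}$. This is a complex unipotent group, and $G_1=H_1(\Sigma;\C)$. Two curves have the same \emph{type} if an orientation preserving homeomorphism takes one to the other up to homotopy. They have the same \emph{extended type} if some homeomorphism does so. A curve is \emph{primitive} if it is not a proper power.

\vskip5pt
\noindent{\bf Theorem A.} (Theorem \ref{thm:types})
{\it For primitive curves $\gamma$ and $\gamma'$ on $\Sigma$ the following are equivalent.
\begin{enumerate}
\item $\gamma$ and $\gamma'$ have the same extended type.
\item For every $n$, some automorphism of the complex Lie group $G_n$ takes $\gamma$ to $\gamma'$.
\end{enumerate}
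The curves have the same type if and only if the automorphisms in (2) can be chosen to preserve the intersection form on $G_1$.}
\vskip5pt

For $n=1$, condition (2) only records whether a curve is null-homologous. Theorem A says that the same test, carried out in all degrees, recovers the type. In particular it recovers the self-intersection number, the inf invariant, and the optimal metric of a filling curve. The analogue for free groups is false. Indeed, $x\mapsto x[x,y]$, $y\mapsto y$ induces an automorphism of every lower central quotient of the free group $\langle x,y\rangle$, although $x[x,y]$ is not part of a basis.

Theorem A comes from a description of how two copies of $\Gamma$ can meet inside $G=\varprojlim G_n$. For an automorphism $\Phi$ of $G$, we call
$$
D_\Phi:=\{x\in\Gamma:\Phi(x)\in\Gamma\}
$$
the \emph{discrete part} of $\Phi$.

\vskip5pt
\noindent{\bf Theorem B.} (Theorems \ref{thm:discrete} and \ref{thm:filling})
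{\it Let $\Phi$ be an automorphism of $G$.
\begin{enumerate}
\item If $D_\Phi$ is not cyclic, then it is the fundamental group of an embedded subsurface of $\Sigma$, and $\Phi$ agrees on $D_\Phi$ with an automorphism of $\Gamma$.
\item If $\Phi$ takes each component of a filling multi-curve to a conjugate of an element of $\Gamma$, then, up to an inner automorphism of $G$, it is induced by a homeomorphism of $\Sigma$.
\end{enumerate}}
\vskip5pt

The group $G$ has many automorphisms that do not come from homeomorphisms. For example, if $c$ is a separating simple curve and $s\in\C$, one may act by the identity on one side of $c$ and conjugate the other side by $c^s$. By item (2), a single filling curve removes all such freedom.

These results yield numerical invariants. For a finite group $P$ and $x\in P$, set
$$
\nu_\gamma(P,x):=|\{\phi\in\operatorname{Hom}(\Gamma,P):\phi(\gamma)=x\}|.
$$
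This counts the based principal $P$-covers of $\Sigma$ with monodromy $x$ along $\gamma$, and it depends only on the extended type of $\gamma$.

\vskip5pt
\noindent{\bf Theorem C.} (Theorem \ref{thm:finite})
{\it Fix a prime $p$. Two primitive curves $\gamma,\gamma'$ have the same extended type if and only if $\nu_\gamma=\nu_{\gamma'}$ on all finite $p$-groups. Two arbitrary elements of $\Gamma$ lie in the same $\Aut(\Gamma)$-orbit if and only if this holds for every prime $p$.}
\vskip5pt

The proofs have three steps. By Poincar\'e duality, $\Phi$ preserves, up to a scalar, the intersection numbers of curves with unipotent local coefficients. We first show that these numbers isolate each individual crossing. This determines $\Phi$ at a crossing up to sliding a complex distance along each of the two strands. Next we show that around a triangle of crossings these distances must be integers. Finally, discreteness spreads from one crossing to the whole subsurface that the curves fill.

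\subsection{Related results:}
The inf invariant and its spectrum are studied in \cite{BM,BMP}. An element whose automorphism orbit is determined by the numbers $\nu_\gamma(P,x)$, for all finite groups $P$, is called \emph{profinitely rigid}. The notion comes from questions about free groups of Amit and Vishne \cite{AV} and Shalev \cite{Sh}; see \cite{PP,HMP,Wi}. The closest earlier result is that of Wang and Xu \cite{WX}, who proved that simple closed curves and their powers are profinitely rigid in $\Gamma$. Theorem C removes the hypothesis of simplicity and uses only groups of prime power order.

The equivariant intersection pairing goes back to Reidemeister; see \cite{Tu,Go}. Boggi and Zalesskii \cite{BZ} used a $p$-adic version of it to detect simplicity and disjointness, and intersection numbers in finite covers also appear in \cite{WX}. Massuyeau and Turaev \cite{MT} studied the pairing on the Malcev completion of a surface with boundary. The idea of using this pairing in a completion is taken from these works. Proposition \ref{prop:integral} is a surface analogue of a special case of the results of Jaikin-Zapirain \cite{JZ} on free groups with exponents, and we prove it directly. When $\Phi$ is an automorphism of $\Gamma$, its fixed subgroup has a description similar to Theorem B(1), due to Jaco and Shalen \cite{JS}. For the relation between self-intersection and the lower central series, see \cite{MP}.

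\subsection{Section plan and notation:}
Section \ref{sec:basics} collects the facts we need about surfaces and Malcev completions. In Section \ref{sec:cosets} we construct functions that separate double cosets in $G$. In Section \ref{sec:crossings} we prove the integrality statement and show that automorphisms of $G$ respect crossings. Section \ref{sec:discrete} describes the discrete part, and Section \ref{sec:types} applies this to curve types and filling curves. Section \ref{sec:final} treats finite $p$-groups and ends with some questions. Table \ref{table:1} lists the main notation.

\begin{table}[ht]
\begin{tabular}{|c|c|c|}
\hline\hline
{\bf Definition}&{\bf Section}&{\bf Notation}\\
\hline\hline
Surface group and its Malcev completion&\ref{sec:intro}&$\Gamma$, $G=\varprojlim G_n$\\ \hline
Discrete part of $\Phi$&\ref{sec:intro}&$D_\Phi$\\ \hline
Axis, and sign of a crossing&\ref{sec:basics}&$\widetilde\alpha$, $\epsilon(\alpha,\beta)$\\ \hline
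Lie algebra of $G$ and its associated graded&\ref{sec:basics}&$\fg$, $\fp$\\ \hline
One-parameter subgroup through $x$&\ref{sec:basics}&$x^\C$\\ \hline
Multiplier of $\Phi$&\ref{sec:basics}&$\kappa(\Phi)$\\ \hline
Regular functions on $G/\beta^\C$&\ref{sec:cosets}&$R_\beta$\\ \hline
Cocycle dual to $\beta$&\ref{sec:crossings}&$c_{\beta,v}$\\
\hline\hline
\end{tabular}
\vskip5pt
\caption{Notation}\label{table:1}
\end{table}

\section{Basics}\label{sec:basics}

\noindent{\bf Topology:}
\vskip5pt

Curves are oriented and not null-homotopic. We use the same letter for a curve and for an element of $\Gamma$ that represents it. By the Dehn--Nielsen--Baer theorem, two curves have the same extended type exactly when they lie in the same $\Aut(\Gamma)$-orbit. We also need the version with boundary. An isomorphism between the fundamental groups of two compact orientable surfaces of negative Euler characteristic that matches their peripheral subgroups is induced by a homeomorphism \cite[Theorems 8.1 and 8.8]{FM}.

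\vskip10pt
\noindent{\bf Geometry:}
\vskip5pt

Fix a hyperbolic metric on $\Sigma$, so that each $\alpha\neq1$ in $\Gamma$ has an oriented axis $\widetilde\alpha\subset\mathbb H^2$. The centralizer of $\alpha$ is the cyclic group generated by its primitive root. The axes of non-commuting elements have no common endpoint. We say that $\alpha$ \emph{crosses} $\beta$ if their axes meet transversely. We let $\epsilon(\alpha,\beta)=\pm1$ be the sign of the crossing, and set $\epsilon(\alpha,\beta)=0$ if there is none. A curve is a power of a simple curve if and only if it crosses none of its conjugates. A multi-curve is \emph{filling} if every nontrivial element of $\Gamma$ crosses a conjugate of one of its components.

Let $D\subset\Gamma$ be a non-cyclic subgroup with limit set $\Lambda$, and let $C\subset\mathbb H^2$ be the convex hull of $\Lambda$. The following facts are standard \cite{Be}. The set $\Lambda$ is perfect, and it is the whole circle if $D$ is normal. The pairs of endpoints of axes of $D$ are dense in $\Lambda\times\Lambda$. If $C/D$ has finite area, then $D$ is finitely generated, and $C/D$ is a compact surface with possibly empty geodesic boundary. In that case a nontrivial element of $D$ is peripheral exactly when no element of $D$ crosses it.

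\begin{lem}\label{lem:hull}
Let $D$ and $C$ be as above.
\begin{enumerate}
\item An element of $\Gamma$ that crosses one element of $D$ crosses two non-commuting elements of $D$.
\item If $h\in\Gamma$ and the interiors of $C$ and $hC$ meet, then some element of $D$ crosses some element of $hDh^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) holds because crossing is an open condition, $\Lambda$ is perfect, and axes are dense. For item (2), the interior of $C$ is exhausted by ideal polygons with vertices in $\Lambda$. Hence there are ideal triangles, with vertices in $\Lambda$ and in $h\Lambda$, whose interiors meet. Since $\Lambda$ is perfect, we may assume that the six vertices are distinct. A side of one triangle then crosses a side of the other, and we approximate these sides by axes.
\end{proof}

\vskip5pt
\noindent{\bf The Malcev completion:}
\vskip5pt

Set $H=H_1(\Sigma;\C)$, and let $\omega=\sum a_i\wedge b_i\in\bigwedge^2H$ for a symplectic basis $a_i,b_i$. Let $\fg_n$ be the Lie algebra of $G_n$, and let $\fg=\varprojlim\fg_n$. A map on $G$ is \emph{regular} if it factors through a morphism of varieties on some $G_n$. An \emph{automorphism} of $G$ is a compatible sequence of automorphisms of the complex groups $G_n$. We use the following results.

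\begin{itemize}
\item The group $\Gamma$ is residually nilpotent \cite{Ba}. The Lie ring $\bigoplus\Gamma_n/\Gamma_{n+1}$ is torsion free, and it is the free Lie ring on $H_1(\Sigma;\Z)$ modulo the ideal generated by $\omega$ \cite{La}. Thus $\Gamma\subset G$. We write $\fp$ for the complexification of this Lie ring, so that $\fp_1=H$ and $\fp_2=\bigwedge^2H/\C\omega$.

\item Every homomorphism from $\Gamma$ to a complex unipotent group extends uniquely to a regular homomorphism on $G$. We call this the \emph{universal property}.

\item Let $A$ be the completion of $\C\Gamma$ with respect to the powers of the augmentation ideal, and let $I^n$ be the closure of the $n$th power. Then $G$ and $\fg$ are the group-like and the primitive elements of $A$. The regular functions on $G$ are the linear functionals on $A$ that vanish on some $I^n$. The associated graded algebra of $A$ is the enveloping algebra $U=U(\fp)$, which is a domain, and that of $\fg$ is $\fp$ (see \cite{Q1} and \cite[Appendix A]{Q2}).

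\item The quotient of a complex unipotent group by a closed subgroup is affine, and the orbits of a unipotent group on an affine variety are closed \cite{Ro}.
\end{itemize}

A nonzero $a\in A$ has an \emph{order}, which is the largest $j$ with $a\in I^j$, and a \emph{leading form} $a_0\in U$ of degree $j$. For $x\in G$ and $t\in\C$ we put $x^t=\exp(t\log x)$ and $x^\C=\{x^t:t\in\C\}$.

An automorphism $\Phi$ of $G$, or of $G_n$ with $n\geq2$, induces a linear map $T$ of $H$. Since $\omega$ spans the kernel of the bracket $\bigwedge^2H\to\fp_2$, we have $T\omega=\kappa\omega$ for some $\kappa\neq0$. We call $\kappa=\kappa(\Phi)$ the \emph{multiplier}. It equals $1$ exactly when $T$ preserves the intersection form. For a homeomorphism it is the degree.

\begin{lem}\label{lem:commute}
Commuting elements of $\fp$, or of $\fg$, are linearly dependent. If $\gamma\in\Gamma$ is primitive and $\gamma^t\in\Gamma$, then $t\in\Z$.
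\end{lem}

\begin{proof}
Since $\dim H\geq4$, any two elements of $\fp$ lie in an ideal $\mathfrak n$ of codimension one. Choose the symplectic basis so that $\mathfrak n$ contains every basis vector except $a_1$. By Lazard elimination \cite{Re}, the Lie algebra $\mathfrak n$ is presented by the generators $\ad(a_1)^kz$, where $k\geq0$ and $z\neq a_1$ is a basis vector, and the relations $\ad(a_1)^k\omega=0$. These relations only express the generators $\ad(a_1)^{k+1}b_1$ in terms of the others. Hence $\mathfrak n$ is free. Subalgebras of a free Lie algebra are free \cite{Re}, so commuting elements of $\mathfrak n$ are dependent.

Now let $\xi,\eta\in\fg$ be nonzero and commute. Their leading forms commute and so are proportional. For a suitable scalar $s$, the element $\eta-s\xi$ is therefore zero or has larger order than $\xi$. It commutes with $\xi$, so the second case is impossible.

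Finally, if $\gamma^t\in\Gamma$ then it centralizes $\gamma$. Thus $\gamma^t=\gamma^m$ with $m\in\Z$, and taking logarithms gives $t=m$.
\end{proof}

In particular, two elements of $G$ fail to commute exactly when their logarithms are linearly independent. The next lemma shows that $G_2$ sees how a family of simple curves divides the genus.

\begin{lem}\label{lem:genus}
Suppose disjoint simple curves $c_1,\dots,c_m$ are the common boundary of two connected subsurfaces $Z,W$ with union $\Sigma$. Orient them all as the boundary of $Z$, or all as the boundary of $W$. Let $c_i',Z',W'$ be a second such configuration. If $\Phi$ is an automorphism of $G$ with $\Phi(c_i)=c_i'$ for all $i$, then
$$\{\chi(Z),\chi(W)\}=\{\chi(Z'),\chi(W')\}.$$
If in addition $m=1$, $\kappa(\Phi)=1$, $c_1=\partial Z$ and $c_1'=\partial Z'$, then $\chi(Z)=\chi(Z')$.
\end{lem}

\begin{proof}
Let $g_Z,g_W$ be the genera, so that $g_Z+g_W=g-m+1$. Let $N\subset H$ be the span of the $c_i$. In a symplectic basis adapted to the decomposition, we have $\omega=\omega_Z+\omega_W$ in $\bigwedge^2(H/N)$, where $\omega_Z$ and $\omega_W$ are the sums over the handles of $Z$ and $W$. These bivectors have ranks $2g_Z$ and $2g_W$, and they are supported on independent subspaces.

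The product $c_1\cdots c_m$ lies in $\Gamma_2$. Its image in $\bigwedge^2(H/N)/\C\omega$ does not change when the factors are permuted or replaced by conjugates. By the standard presentation of $\pi_1(Z)$, this image is $\pm\omega_Z$. Hence $T$ carries the span of $\omega_Z,\omega_W$ onto the span of $\omega_{Z'},\omega_{W'}$. The first span is two-dimensional exactly when $\min(g_Z,g_W)>0$, and then the least rank of a nonzero element is $2\min(g_Z,g_W)$. So the two configurations have the same minimum genus and the same sum of genera. This proves the first assertion.

Under the additional hypotheses we have $N=0$, $T\omega=\omega$, and $T\omega_Z=\omega_{Z'}+s\omega$ for some $s$. The bivector $\omega_Z+t\omega$ is degenerate exactly for $t\in\{0,-1\}$, and the same holds for $Z'$. Thus $s=0$, and $\omega_Z,\omega_{Z'}$ have the same rank.
\end{proof}

\section{Separating double cosets}\label{sec:cosets}

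Invariant functions do not in general separate the orbits of a unipotent group. In this section we show that they do separate the double cosets that we need.

Fix nontrivial $\alpha,\beta\in G$, and set $B=\beta^\C$, $\xi=\log\alpha$ and $\eta=\log\beta$. Let $B_n$ be the image of $B$ in $G_n$. Let $R_\beta$ be the algebra of right $B$-invariant regular functions on $G$. It is the union of the coordinate rings of the affine varieties $G_n/B_n$. We call an orbit $L=\alpha^\C xB$ in $G/B$ a \emph{line} if $\alpha$ does not commute with $x\beta x^{-1}$. The \emph{restriction} of $f\in R_\beta$ to $L$ is the polynomial $f(\alpha^tx)\in\C[t]$.

\begin{lem}\label{lem:restrict}
Let $L=\alpha^\C xB$ be a line. Let $E\subset G/B$ be a finite union of
\begin{enumerate}
\item orbits of $\alpha^\C$ other than $L$,
\item points, and
\item orbits of groups $\delta^\C$, where $\delta\in G$ does not commute with $\alpha$.
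\end{enumerate}
Then the restrictions to $L$ of the functions in $R_\beta$ that vanish on $E$ form a nonzero ideal of $\C[t]$. If only sets of the first kind occur, this ideal is $\C[t]$.
\end{lem}

\begin{proof}
After translating by $x^{-1}$ we may assume that $x=1$. We write $L_n,E_n$ for images in $G_n/B_n$. For large $n$ the vectors $\xi,\eta$ are independent in $\fg_n$, so $t\mapsto\alpha^tB_n$ is a closed embedding. Thus restriction is surjective, and it sends ideals to ideals. By multiplying functions, it suffices to treat the case where $E$ is a single set from the list. The case of a point is clear.

Suppose $E=\alpha^\C yB\neq L$. The sets $\{(t,s):\alpha^t\beta^s=y\text{ in }G_n\}$ form a decreasing sequence of algebraic subsets of $\C^2$ with empty intersection. One of them is therefore empty. For that $n$, the sets $L_n$ and $E_n$ are disjoint and closed. Hence some function is $1$ on $L_n$ and $0$ on $E_n$.

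Finally, let $E$ be an orbit of $\delta^\C$, put $\zeta=\log\delta$, and suppose the ideal is zero. Then $L_n\subset E_n$ for all $n$. Comparing tangent spaces at $\alpha^tB_n$ gives
$$
\xi\in\C\zeta+\C\Ad(\alpha^t)\eta
$$
in every $\fg_n$. The same holds in $\fg$, because a finite-dimensional subspace of $\fg$ injects into some $\fg_n$. As $\xi$ and $\zeta$ are independent, $\Ad(\alpha^t)\eta$ lies in their span for all $t$. This plane therefore contains $\xi$, $\eta$ and $[\xi,\eta]$. So it is a two-dimensional nilpotent Lie algebra, and it is abelian. This contradicts the choice of $\delta$.
\end{proof}

Define a locally nilpotent derivation of $R_\beta$ by
$$
\partial f(x)=\frac{d}{dt}\Big|_{t=0}f(\alpha^tx).
$$
In terms of functionals on $A$, the algebra $R_\beta$ consists of the regular functions that vanish on $A\eta$, and $\partial f(a)=f(\xi a)$.

\begin{lem}\label{lem:antiderivative}
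We have $R_\beta=\partial R_\beta+\C$.
\end{lem}

\begin{proof}
Let $\xi_0,\eta_0\in\fp$ be the leading forms, and let $d$ be the degree of $\xi_0$. We first show that left multiplication by $\xi_0$ is injective on the positive degree part of $U/U\eta_0$.

If $\xi_0$ and $\eta_0$ are independent, take an ordered basis of $\fp$ with $\xi_0$ first and $\eta_0$ last. By the Poincar\'e--Birkhoff--Witt theorem, $U/U\eta_0$ is a free $\C[\xi_0]$-module, and injectivity follows.

If they are proportional, then $\xi_0$ acts on $U/U\xi_0$ as $\ad(\xi_0)$. The graded pieces of the Poincar\'e--Birkhoff--Witt filtration of this module are the symmetric powers of $M=\fp/\C\xi_0$. So it suffices to show that $\ad(\xi_0)$ is injective on $M^{\otimes k}$ for $k\geq1$. It is injective on $M$ by Lemma \ref{lem:commute}, and it raises degrees by $d$. Grade $M^{\otimes k}$ by the degree of the first factor. If $w\neq0$ has top component $w'$, then $\ad(\xi_0)w$ has top component $(\ad(\xi_0)\otimes1)w'\neq0$. This proves injectivity in both cases.

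Next we claim that for $a\in I$ and $n\geq1$,
\begin{equation}\label{eq:cancel}
\xi a\in A\eta+I^{n+d}\quad\Longrightarrow\quad a\in A\eta+I^n.
\end{equation}
If not, subtract an element of $A\eta$ from $a$ so that its order $j$ is as large as possible. Then $1\leq j<n$ and $a_0\notin U\eta_0$. The element $\xi a$ has order $j+d<n+d$, so it has the same leading form as some $b\eta$. This gives $\xi_0a_0=b_0\eta_0$, contradicting the injectivity just proved.

Now let $f\in R_\beta$ vanish on $I^n$. By \eqref{eq:cancel}, there is a well-defined functional $F$ on $\xi I+A\eta+I^{n+d}$ that vanishes on the last two summands and satisfies $F(\xi a)=f(a)$ for $a\in I$. Extend it linearly to $A$. Then $F\in R_\beta$. The functional $f-\partial F$ vanishes on $I$, so it is a constant function on $G$.
\end{proof}

\begin{prop}[Separation]\label{prop:separate}
Let $L=\alpha^\C xB$ be a line, and let $E$ be a finite union of other orbits of $\alpha^\C$ in $G/B$. There is a regular function $u$ on $G$, invariant under $\alpha^\C$ on the left and $\beta^\C$ on the right, with $u=1$ on $L$ and $u=0$ on $E$.
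\end{prop}

\begin{proof}
By Lemma \ref{lem:restrict}, some $F\in R_\beta$ vanishes on $E$ and restricts to the polynomial $t$ on $L$. Put $f=\partial F$. Then $f=1$ on $L$, $f=0$ on $E$, and $\partial^jf=0$ on $L\cup E$ for $j\geq1$.

By Lemma \ref{lem:antiderivative}, every element of $\partial R_\beta$ has an antiderivative in $\partial R_\beta$. So there are functions $f_0=f,f_1,f_2,\dots$ in $R_\beta$ with $\partial f_j=f_{j-1}$ for $j\geq 1$. Set
$$
u=2\sum_{j\geq0}(-1)^j(\partial^jf)\,f_j-f^2.
$$
The sum is finite, and its derivative telescopes to $f\,\partial f$. Hence $\partial u=0$, so $u$ is left $\alpha^\C$-invariant. On $L\cup E$ only the term $j=0$ survives, and there $u=f^2$.
\end{proof}

\section{Crossings in the Malcev completion}\label{sec:crossings}

\noindent{\bf Dual cocycles:}
\vskip5pt

Let $V$ be a finite-dimensional regular representation of $G$. A cocycle $c:\Gamma\to V$ satisfies $c(xy)=c(x)+xc(y)$, and so it defines a unipotent representation on $V\oplus\C$. By the universal property it extends uniquely to a regular cocycle on $G$, which we denote by the same letter.

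Let $1\neq\beta\in\Gamma$, and let $v\in V$ be fixed by $\beta$. Choose a point $o\in\mathbb H^2$ that lies on no translate of $\widetilde\beta$, and define
\begin{equation}\label{eq:cocycle}
c_{\beta,v}(x)=\sum_{h\in\Gamma/\langle\beta\rangle}\big([o,xo]\cdot h\widetilde\beta\big)\,hv,\qquad x\in\Gamma.
\end{equation}
Here the dot denotes the algebraic intersection number. This finite sum is a cocycle, and its class is Poincar\'e dual to the cycle $\beta\otimes v$ (compare \cite{Go}). Explicitly, the cup product gives a nondegenerate pairing $\langle\ ,\ \rangle$ of $H^1(\Gamma;V^*)$ with $H^1(\Gamma;V)$. With a fixed choice of its sign,
\begin{equation}\label{eq:dual}
\langle e,c_{\beta,v}\rangle=e(\beta)(v)\qquad\text{for every cocycle }e:\Gamma\to V^*.
\end{equation}
If $1\neq\alpha\in\Gamma$ fixes $\lambda\in V^*$, then $\lambda(c(\alpha))$ depends only on the cohomology class of $c$. Grouping the terms of \eqref{eq:cocycle} into $\langle\alpha\rangle$-orbits gives
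\begin{equation}\label{eq:pairing}
\lambda\big(c_{\beta,v}(\alpha)\big)=\sum_{h\in\langle\alpha\rangle\backslash\Gamma/\langle\beta\rangle}\epsilon(\alpha,h\beta h^{-1})\,\lambda(hv).
\end{equation}

\vskip5pt
\noindent{\bf Integrality:}
\vskip5pt

\begin{prop}\label{prop:integral}
Let $\delta_i,g_i\in\Gamma$ and $t_i\in\C$, with $\delta_1$ primitive, and suppose that
\begin{equation}\label{eq:relation}
\delta_1^{t_1}g_1\,\delta_2^{t_2}g_2\cdots\delta_m^{t_m}g_m=1
\end{equation}
in $G$. Put $x_i=\delta_1^{t_1}g_1\cdots\delta_{i-1}^{t_{i-1}}g_{i-1}$. If $x_i\delta_ix_i^{-1}$ does not commute with $\delta_1$ for any $i\geq2$, then $t_1\in\Z$.
\end{prop}

\begin{proof}
Write $\delta=\delta_1$. Choose a surjection $\phi:\Gamma\to\Z$ with $\phi(\delta)=0$, and extend it to $G\to\C$. There is an element $\beta\in\Gamma$ that crosses $\delta$ and has $\phi(\beta)=1$. Indeed, take $\beta_0$ with $\phi(\beta_0)=1$ and $w\in[\Gamma,\Gamma]$ crossing $\delta$. No element of $\Gamma$ takes one endpoint of $\widetilde w$ to the other, so the axes of $w^k\beta_0w^k$ converge to $\widetilde w$. We let $\beta=w^k\beta_0w^k$ with $k$ large. We set $B=\beta^\C$ and choose the base point $o$ on $\widetilde\delta$.

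The algebra $R_\beta$ is a union of finite-dimensional subspaces that are invariant under left translation. Apply \eqref{eq:cocycle} to the duals of these subspaces, with $v$ the evaluation at $1$. The extensions to $G$ are compatible by uniqueness, so they define a cocycle $c$ on $G$ with values in the dual of $R_\beta$. For $x\in\Gamma$ it is a finite sum of evaluations,
$$
c(x)(f)=\sum_j\epsilon_jf(h_j),\qquad\epsilon_j=\pm1,\quad h_j\in\Gamma.
$$
For $s\in\C$ and $P\in\C[t]$, define $\sigma_s(P)=Q(s)-Q(0)$, where $Q$ is a polynomial with $Q(t+1)-Q(t)=P(t)$. Then
\begin{equation}\label{eq:power}
c(x^s)(f)=\sum_j\epsilon_j\,\sigma_s\big(f(x^th_j)\big).
\end{equation}
This is because both sides are polynomials in $s$, and they agree at the positive integers by the cocycle identity.

Take $x=\delta$. The geodesics $h_j\widetilde\beta$ are then the translates of $\widetilde\beta$ that cross $[o,\delta o]$. There is at least one, and they lie in distinct $\langle\delta\rangle$-orbits. Each $L_j=\delta^\C h_jB$ is a line. These lines are distinct. For if $\delta^th_i\beta^s=h_j$, then applying $\phi$ shows that $s\in\Z$. So $\delta^t\in\Gamma$, hence $t\in\Z$ by Lemma \ref{lem:commute}, and $i=j$.

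Applying $c$ to \eqref{eq:relation} gives
$$
0=\sum_ix_i\,c(\delta_i^{t_i})+\sum_ix_i\delta_i^{t_i}\,c(g_i).
$$
Evaluate this on $f\in R_\beta$ and expand using \eqref{eq:power}. One term is $\epsilon_1\sigma_{t_1}(f(\delta^th_1))$. All the others are zero if $f$ vanishes on a certain set $E$. This set is a finite union of lines $L_j$ with $j\geq2$, of points, and of orbits of the groups $(x_i\delta_ix_i^{-1})^\C$ with $i\geq2$. By Lemma \ref{lem:restrict}, there is a polynomial $q\neq0$ such that $\sigma_{t_1}(qP)=0$ for all $P\in\C[t]$.

The generating function of $\sigma_{t_1}$ is
$$
\Theta(z)=\sum_{k\geq0}\sigma_{t_1}(t^k)\frac{z^k}{k!}=\frac{e^{t_1z}-1}{e^z-1},
$$
and we have shown that $q(d/dz)\Theta=0$. Solutions of a nonzero linear differential equation with constant coefficients are entire. Thus $\Theta$ has no pole at $2\pi\sqrt{-1}$, and $t_1\in\Z$.
\end{proof}

\begin{lem}\label{lem:two}
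If $\alpha,\beta\in\Gamma$ are primitive and do not commute, and $\alpha^s\beta^t\in\Gamma$, then $s,t\in\Z$.
\end{lem}

\begin{proof}
Proposition \ref{prop:integral} with $m=2$ and $g_1=1$ gives $s\in\Z$. Then $\beta^t\in\Gamma$, so $t\in\Z$.
\end{proof}

\vskip5pt
\noindent{\bf Invariance of crossings:}
\vskip5pt

Let $\Phi$ be an automorphism of $G$ with multiplier $\kappa$. We write $V^\Phi$ for the space $V$ on which $x$ acts as $\Phi(x)$. The map $c\mapsto c\circ\Phi$ is a bijection from cocycles with values in $V$ to cocycles with values in $V^\Phi$.

\begin{lem}\label{lem:cup}
For cocycles $e$ and $c$ with values in $V^*$ and $V$, we have $\langle e\circ\Phi,c\circ\Phi\rangle=\kappa\langle e,c\rangle$.
\end{lem}

\begin{proof}
Let $H^2(G)$ be the cohomology of $G$ defined by regular $\C$-valued cochains. We recall why restriction $H^2(G)\to H^2(\Gamma;\C)=\C$ is injective. A regular $2$-cocycle defines a central extension $\widetilde G_n$ of some $G_n$ by $\C$, and $\widetilde G_n$ is a unipotent group. If the cocycle is a coboundary on $\Gamma$, then $\Gamma\to G_n$ lifts to $\widetilde G_n$. By the universal property so does $G\to G_n$, and the cocycle is a regular coboundary.

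Cup products of regular cocycles are regular. Taking trivial coefficients, we see that $H^2(G)$ is one-dimensional. Since $T\omega=\kappa\omega$, we also see that $\Phi$ acts on it by $\kappa$. The lemma now follows from the naturality of the cup product on $G$.
\end{proof}

\begin{prop}\label{prop:cross}
Let $\alpha,\beta,\alpha',\beta'\in\Gamma$ and $y\in G$. Suppose that $\alpha$ crosses $\beta$, and that
$$\Phi(\alpha)=\alpha',\qquad\Phi(\beta)=y\beta'y^{-1}.$$
\begin{enumerate}
\item We have $y=(\alpha')^s\,h\,(\beta')^t$ for some $h\in\Gamma$ and $s,t\in\C$.
\item If $y=1$, then $\alpha'$ crosses $\beta'$. If also $\kappa=1$, then $\epsilon(\alpha',\beta')=\epsilon(\alpha,\beta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u$ be a regular function that is invariant under $(\alpha')^\C$ on the left and $(\beta')^\C$ on the right. Let $V$ be the span of its right translates, let $v=u\in V$, and let $\lambda$ be evaluation at $1$. Then $u(x)=\lambda(xv)$, the vector $v$ is fixed by $\beta'$, and $\lambda$ is fixed by $\alpha'$. In $V^\Phi$ the vector $yv$ is fixed by $\beta$, so we may form the cocycle $c_{\beta,yv}$ with values in $V^\Phi$.

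For every cocycle $e$ with values in $V^*$ we have
$$e(y\beta'y^{-1})=(1-y\beta'y^{-1})e(y)+ye(\beta'),$$
and so $e(\Phi(\beta))(yv)=e(\beta')(v)$. By Lemma \ref{lem:cup} and \eqref{eq:dual},
$$
\langle e\circ\Phi,\,c_{\beta',v}\circ\Phi\rangle=\kappa\,e(\beta')(v)=\kappa\,\langle e\circ\Phi,\,c_{\beta,yv}\rangle.
$$
The pairing is nondegenerate, so $c_{\beta',v}\circ\Phi$ is cohomologous to $\kappa\,c_{\beta,yv}$. Evaluate both cocycles at $\alpha$ and apply $\lambda$. By \eqref{eq:pairing},
\begin{equation}\label{eq:main}
\sum_{h\in\langle\alpha'\rangle\backslash\Gamma/\langle\beta'\rangle}\epsilon(\alpha',h\beta'h^{-1})\,u(h)
=\kappa\sum_{h\in\langle\alpha\rangle\backslash\Gamma/\langle\beta\rangle}\epsilon(\alpha,h\beta h^{-1})\,u(\Phi(h)y).
\end{equation}

Since $\alpha$ and $\beta$ do not commute, $L=(\alpha')^\C y(\beta')^\C$ is a line. By Proposition \ref{prop:separate}, we may choose $u$ to be $1$ on $L$ and $0$ on the finitely many other double cosets that occur in \eqref{eq:main} with a nonzero sign.

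We have $\Phi(h)y\in L$ exactly when $h\in\alpha^\C\beta^\C$. By Lemma \ref{lem:two}, such an $h$ is an integer power of the primitive root of $\alpha$ times an integer power of the primitive root of $\beta$. Hence $\epsilon(\alpha,h\beta h^{-1})=\epsilon(\alpha,\beta)$. The element $h=1$ is of this kind. So the right side of \eqref{eq:main} is a positive integer multiple of $\kappa\,\epsilon(\alpha,\beta)$, and it is not zero. It follows that some $h\in\Gamma$ lies in $L$, which proves item (1).

If $y=1$, the same reasoning shows that every nonzero term on the left equals $\epsilon(\alpha',\beta')$. This proves item (2).
\end{proof}

\section{The discrete part of an automorphism}\label{sec:discrete}

Throughout this section $\Phi$ is an automorphism of $G$ whose discrete part $D=D_\Phi$ is not cyclic.

\begin{lem}\label{lem:spread}
Suppose $\Phi(\beta)=y\beta'y^{-1}$ with $\beta,\beta'\in\Gamma$ and $y\in G$. If $\beta$ crosses an element of $D$, then $y\in\Gamma\,(\beta')^\C$. In particular, $\beta\in D$.
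\end{lem}

\begin{proof}
By Lemma \ref{lem:hull}, $\beta$ crosses non-commuting elements $\alpha_1,\alpha_2\in D$. Let $\delta_i\in\Gamma$ be the primitive root of $\Phi(\alpha_i)$. Proposition \ref{prop:cross} gives
$$
y=\delta_1^{s_1}h_1(\beta')^{t_1}=\delta_2^{s_2}h_2(\beta')^{t_2},\qquad h_1,h_2\in\Gamma.
$$
Therefore
$$
\delta_1^{s_1}\,h_1\,(\beta')^{t_1-t_2}\,h_2^{-1}\,\delta_2^{-s_2}=1.
$$
For this relation, the conjugates that appear in Proposition \ref{prop:integral} are $y\beta'y^{-1}=\Phi(\beta)$ and $\delta_2$. Neither commutes with $\delta_1$, because neither $\beta$ nor $\alpha_2$ commutes with $\alpha_1$. Hence $s_1\in\Z$, and $y\in\Gamma\,(\beta')^\C$.
\end{proof}

\begin{thm}\label{thm:discrete}
There is a compact, connected, $\pi_1$-injective subsurface $S\subset\Sigma$ with $D=\pi_1(S)$, for a suitable path to the base point. There is an automorphism of $\Gamma$ that agrees with $\Phi$ on $D$. If $\kappa(\Phi)=1$, it can be chosen to preserve orientation.
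\end{thm}

\begin{proof}
\emph{The subsurface.} Let $C$ be the convex hull of the limit set of $D$. Suppose that $h\in\Gamma$ and that the interiors of $C$ and $hC$ meet. By Lemma \ref{lem:hull}, there are non-commuting $\beta_1,\beta_2\in D$ such that each $h\beta_ih^{-1}$ crosses an element of $D$. Let $\delta_i$ be the primitive root of $\Phi(\beta_i)$. Applying Lemma \ref{lem:spread} to $h\beta_ih^{-1}$ with $y=\Phi(h)$ gives
$$
\Phi(h)=h_1\delta_1^{t_1}=h_2\delta_2^{t_2},\qquad h_1,h_2\in\Gamma.
$$
Then $\delta_1^{t_1}\delta_2^{-t_2}\in\Gamma$. By Lemma \ref{lem:two} we have $t_1\in\Z$, and so $h\in D$.

Thus the interior of $C/D$ embeds in $\Sigma$. In particular $C/D$ has finite area, so it is a compact surface with geodesic boundary. Removing a thin collar of its boundary gives $S$. The same argument applies to $\Phi^{-1}$, whose discrete part is $D'=\Phi(D)$, and gives a subsurface $S'$.

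If $S=\Sigma$, then $D'\cong\Gamma$ is not free, so $S'=\Sigma$. In this case $\Phi$ restricts to an automorphism of $\Gamma$ of degree $\kappa(\Phi)$, and we are done. Assume from now on that $S$, and hence $S'$, has boundary.

\vskip5pt
\emph{The homeomorphism on $S$.} By Proposition \ref{prop:cross}(2), applied to $\Phi$ and $\Phi^{-1}$, two elements of $D$ cross if and only if their images do. So $\Phi:D\to D'$ matches the peripheral subgroups, and it is induced by a homeomorphism $f:S\to S'$. If $\kappa(\Phi)=1$, then $f$ preserves the signs of crossings, so it preserves orientation.

\vskip5pt
\emph{The complement.} Let $c_1,\dots,c_b\in D$ represent the boundary curves, oriented as $\partial S$, and put $c_i'=\Phi(c_i)$. The $c_i'$ are all oriented as $\partial S'$, or all oppositely. The components $Z_1,\dots,Z_r$ of the complement of $S$ partition the $c_i$ into blocks. A linear combination of the $c_i$ vanishes in $H$ exactly when its coefficients are constant on each block. The linear map $T$ takes $c_i$ to $c_i'$, so the $c_i'$ are partitioned in the same way. Let $Z_j'$ be the complementary component of $S'$ with boundary $f(\partial Z_j)$.

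Put $e_j=-\chi(Z_j)$ and $e_j'=-\chi(Z_j')$. No component is a disc, so these numbers are nonnegative. Since $\chi(S)=\chi(S')<0$,
\begin{equation}\label{eq:euler}
\sum_je_j=\sum_je_j'<2g-2.
\end{equation}
The complements of $Z_j$ and $Z_j'$ are connected. By Lemma \ref{lem:genus}, either $e_j=e_j'$ or $e_j+e_j'=2g-2$. If $e_j\neq e_j'$ for one index, then the equality in \eqref{eq:euler} forces this to happen for at least two indices. This gives $\sum(e_j+e_j')\geq2(2g-2)$, contradicting the inequality in \eqref{eq:euler}.

Hence $Z_j$ and $Z_j'$ have the same genus for every $j$. The map $f$ either preserves the orientations of all boundary curves or reverses them all, so it extends over each $Z_j$. A suitable lift of the resulting homeomorphism of $\Sigma$ induces the required automorphism of $\Gamma$.
\end{proof}

\section{Curve types and designer metrics}\label{sec:types}

To apply Theorem \ref{thm:discrete} we need a non-cyclic discrete part. One crossing is enough to produce it.

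\begin{lem}\label{lem:normalize}
Suppose that $\alpha$ crosses $\beta$, that $\Phi(\alpha)\in\Gamma$, and that $\Phi(\beta)$ is conjugate in $G$ to an element of $\Gamma$. After composing $\Phi$ with conjugation by an element of $\Phi(\alpha)^\C$, we have $\alpha,\beta\in D_\Phi$. This changes neither $\Phi(\alpha)$ nor $\kappa(\Phi)$.
\end{lem}

\begin{proof}
In the notation of Proposition \ref{prop:cross}(1), we have $\Phi(\beta)=(\alpha')^s\,h\beta'h^{-1}\,(\alpha')^{-s}$. Conjugate by $(\alpha')^{-s}$.
\end{proof}

\begin{thm}[Curve types]\label{thm:types}
Let $\gamma,\gamma'$ be curves on $\Sigma$. If both are powers of simple curves, assume that they have the same exponent. Then they have the same extended type if and only if, for every $n\geq2$, some automorphism of $G_n$ takes $\gamma$ to $\gamma'$. They have the same type if and only if these automorphisms can be chosen with multiplier $1$.
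\end{thm}

\begin{proof}
The conditions are clearly necessary. For the converse, let $K_n$ be the set of automorphisms of $G_n$ that take $\gamma$ to $\gamma'$. For the second assertion, we also require the multiplier to be $1$. Then $K_n$ is a coset of an algebraic subgroup of $\Aut(G_n)$. The image of $K_m$ in $K_n$ is again such a coset, so it is Zariski closed. These images decrease with $m$ and therefore stabilize. The stable images are nonempty and map onto one another. Hence there is an automorphism $\Phi$ of $G$ with $\Phi(\gamma)=\gamma'$, and with multiplier $1$ in the second case.

Suppose that $\gamma$ crosses a conjugate $\beta$ of itself. By Lemma \ref{lem:normalize}, we may assume that $D_\Phi$ contains $\gamma$ and $\beta$. Theorem \ref{thm:discrete} then gives an automorphism of $\Gamma$ that takes $\gamma$ to $\gamma'$, and it preserves orientation if $\kappa(\Phi)=1$. If $\gamma'$ crosses one of its conjugates, we argue in the same way with $\Phi^{-1}$.

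Otherwise both curves are powers of simple curves, with the same exponent. Roots in $G$ are unique, so we may assume that both are simple. A simple curve is separating exactly when it vanishes in $H$. Thus both curves are separating or neither is. All oriented non-separating simple curves have the same type. The type of an oriented separating curve is determined by the genus of the side that it bounds, and its extended type by the unordered pair of genera. So the separating case follows from Lemma \ref{lem:genus}.
\end{proof}

Recall that for a filling curve $\gamma$, the infimum $m_\gamma$ is attained at a unique marked hyperbolic structure $X_\gamma$, its \emph{optimal} or \emph{designer metric} \cite{BM}.

\begin{thm}[Filling curves]\label{thm:filling}
Suppose that an automorphism $\Phi$ of $G$ takes each component of a filling multi-curve to a conjugate of an element of $\Gamma$. Then, after composition with an inner automorphism, $\Phi$ is the extension of an automorphism of $\Gamma$.

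Moreover, the outer automorphisms of $G$ that fix the conjugacy class of a filling curve $\gamma$ form a finite group, and each is induced by an isometry of $X_\gamma$.
\end{thm}

\begin{proof}
Some component $\alpha$ crosses a conjugate of a component. Compose $\Phi$ with an inner automorphism so that $\Phi(\alpha)\in\Gamma$. By Lemma \ref{lem:normalize}, we may then assume that $D_\Phi$ is not cyclic. Let $S$ be the subsurface given by Theorem \ref{thm:discrete}.

Suppose that $S$ has a boundary curve $c\in D_\Phi$. Since the multi-curve fills, $c$ crosses a conjugate $\beta$ of one of its components. Lemma \ref{lem:spread} gives $\beta\in D_\Phi$. This is impossible, because $c$ is peripheral. Hence $S=\Sigma$, and $\Phi$ restricts to an automorphism of $\Gamma$. By the universal property, this restriction determines $\Phi$.

If $\Phi$ fixes the conjugacy class of a filling curve $\gamma$, we may take $\alpha=\gamma$ and $\Phi(\gamma)=\gamma$ above. The resulting mapping class fixes $\gamma$. By uniqueness of the optimal metric it fixes $X_\gamma$, so it is represented by an isometry of $X_\gamma$. There are finitely many such isometries.
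\end{proof}

\begin{rem}\label{rem:level}
There are finitely many types of primitive curves with at most $k$ self-intersections. By Theorem \ref{thm:types}, they are all distinguished in a single group $G_n$. We denote the least such $n$ by $n(k)$. No $n$ works for all $k$. Indeed, let $a$ be a non-separating simple curve, and choose $w\in\Gamma_{n+1}$ that crosses one of its conjugates. For large $j$, the curve $w^jaw^j$ is primitive and not simple, and it equals $a$ in $G_n$.
\end{rem}

\section{Finite $p$-groups and final remarks}\label{sec:final}

\noindent{\bf Counting covers:}
\vskip5pt

The passage from counts of homomorphisms to automorphisms of a completion, in the first part of the next proof, is standard; compare \cite{HMP}.

\begin{thm}\label{thm:finite}
Let $\gamma,\gamma'$ be curves on $\Sigma$.
\begin{enumerate}
\item Fix a prime $p$, and suppose that $\nu_\gamma=\nu_{\gamma'}$ on all finite $p$-groups. If both curves are powers of simple curves, assume that they have the same exponent. Then $\gamma$ and $\gamma'$ have the same extended type.
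\item If $\nu_\gamma=\nu_{\gamma'}$ on all groups of prime power order, then $\gamma$ and $\gamma'$ have the same extended type.
\end{enumerate}
\end{thm}

\begin{proof}
For item (1), sort homomorphisms by their image and induct on $|P|$. This shows that, for each finite $p$-group $P$ and $x\in P$, as many surjections $\Gamma\to P$ send $\gamma$ to $x$ as send $\gamma'$ to $x$.

Fix $n$, put $N=\Gamma/\Gamma_{n+1}$, and let $P_j$ be the quotient of $N$ by the subgroup generated by all $p^j$th powers. This is a finite $p$-group. By the previous paragraph, some surjection $\Gamma\to P_j$ sends $\gamma$ to the class of $\gamma'$. Every homomorphism $\Gamma\to P_j$ factors through the quotient map $\Gamma\to P_j$, so we obtain an automorphism of $P_j$ that takes $\gamma$ to $\gamma'$. As $j$ varies, these automorphisms form an inverse system of nonempty finite sets. Hence some automorphism $\Psi$ of the pro-$p$ completion $\widehat N=\varprojlim P_j$ takes $\gamma$ to $\gamma'$.

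The group $G_n$ is defined over $\Q$. In Malcev coordinates, the inclusions $N\subset\widehat N\subset G_n(\Q_p)$ are the inclusions $\Z^r\subset\Z_p^r\subset\Q_p^r$. Choose an embedding of fields $\Q_p\to\C$. Then $\Psi|_N$ becomes a homomorphism $N\to G_n$. By the universal property, it extends to an algebraic endomorphism of $G_n$ that takes $\gamma$ to $\gamma'$. On $H$ this endomorphism is given by a matrix in $\mathrm{GL}_{2g}(\Z_p)$. Since $G_n$ is unipotent, it is an automorphism. Theorem \ref{thm:types} now proves item (1).

For item (2), it remains to show that powers $\gamma,\gamma'$ of simple curves have the same exponent under this hypothesis. The class of a non-separating simple curve is indivisible in $\Gamma/\Gamma_2$. The class $\pm\omega_Z$ of a separating simple curve is indivisible in $\Gamma_2/\Gamma_3=\bigwedge^2H_1(\Sigma;\Z)/\Z\omega$. To see this, take the coefficient of a handle in $Z$ minus that of a handle outside $Z$. Thus the exponent is the divisibility of the leading term in $\Gamma_i/\Gamma_{i+1}$, where $i=1$ or $2$. For each $p$, the automorphism $\Psi$ with $n=2$ induces automorphisms of the groups $(\Gamma_i/\Gamma_{i+1})\otimes\Z_p$, and these match the leading terms of $\gamma$ and $\gamma'$. So the two exponents have the same $p$-adic valuation for every $p$, and they are equal.
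\end{proof}

The trivial element is also determined by these counts, since the automorphisms of $G_n$ constructed above fix it and $\Gamma\subset G$. This completes the proof of Theorem C. Notice that the proof only uses that $\gamma$ and $\gamma'$ have the same set of images under surjections to each $P$, which is the form of the hypothesis in \cite{WX}.

\vskip10pt
\noindent{\bf Final remarks:}
\vskip5pt

Our arguments pass to the limit $G$, and they give no explicit bound on the nilpotency class needed to distinguish two given curves.

\begin{itemize}
\item {\bf Question 1:} How fast does the function $n(k)$ of Remark \ref{rem:level} grow? Is it bounded by a polynomial in $k$?

\item {\bf Question 2:} By Theorem A, the inf invariant of a primitive curve depends only on its orbits in the groups $G_n$. Is there a formula for $m_\gamma$ in these terms?

\item {\bf Question 3:} If two pseudo-Anosov elements of the Torelli group are conjugate as outer automorphisms of $G$, must they be conjugate in the extended mapping class group?
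\end{itemize}

\end{document}
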